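\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{mthm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\L}{\mathscr{L}}
\renewcommand{\H}{\mathscr{H}}
\newcommand{\QQ}{\mathscr{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rest}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}
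\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\BV}{BV}

\title[Renormalization for autonomous vector fields in 2D]{A characterization of renormalization and uniqueness for autonomous vector fields in 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the autonomous vector fields $b\in L^2_{\loc}(\R^2;\R^2)$ which have the renormalization property, and those for which nonnegative bounded solutions of
\[
\partial_t\rho+\dive(\rho b)=0
\]
are unique. Nothing is assumed on the derivatives or on the divergence of $b$. Under the usual growth condition, uniqueness holds if and only if no mass can leave the set $\{b=0\}$. Renormalization holds if and only if no mass can leave or enter it. For nearly incompressible fields the uniqueness criterion covers all bounded solutions. As an application we find the optimal substitute for the $\BV$ assumption in the theorem of Bianchini, Bonicatto and Gusev: an $L^1$ modulus of continuity $\omega$ guarantees renormalization if and only if $\int_0^1 \log(1/h)\,\omega(h)^{-1}\,dh=\infty$.

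\medskip
\noindent\textsc{Keywords}: transport equation, continuity equation, renormalization, nearly incompressible vector fields, weak Sard property, triods.

\medskip
\noindent\textsc{MSC (2020)}: 35F10, 35Q49, 35A02, 34A12.
\end{abstract}

\maketitle

\section{Introduction and notation}

Let $b\colon\R^2\to\R^2$ be a locally integrable Borel vector field, independent of time, and let $I=(0,T)$. This paper deals with the \emph{continuity equation}
\begin{equation}\label{eq:CE}
\partial_t v+\dive(vb)=0
\end{equation}
and with the associated \emph{transport equation} $\partial_t u+b\cdot\nabla u=0$. Our purpose is to determine exactly which locally square integrable fields $b$ have the uniqueness and renormalization properties.

By a \emph{bounded solution} we mean a function $v\in L^\infty(I\times\R^2)$ satisfying \eqref{eq:CE} in $\mathscr D'(I\times\R^2)$. It has a weakly$^\star$ continuous representative $[0,T]\ni t\mapsto v_t\in L^\infty(\R^2)$, and $v_0$, $v_T$ are its initial and final data. When $\dive b$ is only a distribution, the transport equation is interpreted with the help of a density, as in \cite{DeL,BBG}. We allow densities to vanish.

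\begin{definition}
A \emph{density} of $b$ is a nonnegative bounded solution of \eqref{eq:CE}. The field $b$ is \emph{nearly incompressible} if it has a density which is bounded away from zero.
\end{definition}

\begin{definition}
Let $\rho$ be a density. A function $u\in L^\infty(I\times\R^2)$ is a \emph{$\rho$-weak solution} of the transport equation if $\rho u$ solves \eqref{eq:CE}. The field $b$ has the \emph{renormalization property with respect to $\rho$} if $\beta(u)$ is a $\rho$-weak solution whenever $u$ is one and $\beta\in C^1(\R)$.
\end{definition}

Every bounded field with bounded divergence is nearly incompressible (see \cite{DeL,BBG}).

In arbitrary dimension, renormalization is obtained from weak differentiability of the field. It was proved by DiPerna and Lions \cite{DL} for Sobolev fields and by Ambrosio \cite{Amb} for $\BV$ fields with absolutely continuous divergence. Bianchini, Bonicatto and Gusev \cite{BBG} proved it for bounded, compactly supported, autonomous, nearly incompressible $\BV$ fields on $\R^2$, after the case of a steady density had been treated in \cite{BG}. Bianchini and Bonicatto \cite{BB} then settled the nearly incompressible $\BV$ case in all dimensions, and with it Bressan's compactness conjecture. Recently Ambrosio, Bianchini, Renzi and Vitillaro \cite{ABRV} obtained uniqueness of nonnegative solutions for $\BV$ and certain $SBD$ fields under one-sided compression bounds. They also showed that uniqueness is tied to a non-branching property of trajectories.

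For autonomous \emph{divergence-free} fields in the plane a Hamiltonian is available, and differentiability is not needed. After the results of \cite{BD,Hau} under nondegeneracy assumptions, Alberti, Bianchini and Crippa \cite{ABC13,ABC14} showed that, for bounded compactly supported $b$, uniqueness is equivalent to the \emph{weak Sard property} of the Hamiltonian. Gusev and Korobkov \cite{GK} extended this criterion to $b\in L^2$ and proved that it characterizes renormalization as well. For bounded fields of this kind forward and backward uniqueness are equivalent \cite{GKPZ}, while the chain rule for the divergence does not imply renormalization \cite{DG}.

Here we give a necessary and sufficient condition which requires no information on the divergence. It concerns the zero set
\[
Z:=\{x\in\R^2: b(x)=0\}.
\]

\begin{definition}\label{def:outflow}
The field $b$ has \emph{no outflow} if there are smooth functions $\phi_n\colon\R^2\to[0,1]$ such that
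\[
\phi_n\to\1_Z\qquad\text{and}\qquad (b\cdot\nabla\phi_n)^-\to0\qquad\text{in }L^1_{\loc}(\R^2).
\]
Otherwise $b$ has \emph{outflow}. We say that $b$ has \emph{inflow} if $-b$ has outflow.
\end{definition}

By Lemma~\ref{l:dual}, absence of outflow is a one-sided locality property of the divergence: if $w\ge0$ is bounded and compactly supported and $\dive(wb)\in L^\infty$, then $\dive(wb)\le0$ a.e.\ on $Z$. Our main result is the following.

\begin{mthm}
Let $b\in L^2_{\loc}(\R^2;\R^2)$.
\begin{enumerate}
\item The field $b$ has the renormalization property with respect to every density if and only if it has neither outflow nor inflow.
\item Suppose that $|b|/(1+|x|)\in L^1(\R^2)+L^\infty(\R^2)$. Then the densities of $b$ are uniquely determined by their initial data if and only if $b$ has no outflow.
\end{enumerate}
If $b$ is nearly incompressible, then in {\rm(1)} ``every density'' may be replaced by any single density bounded away from zero, and in {\rm(2)} ``densities'' may be replaced by ``bounded solutions''.
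\end{mthm}

For compactly supported divergence-free fields, comparison with \cite{GK} shows that absence of outflow is equivalent to the weak Sard property. In general, the following sufficient condition is easy to check.

\begin{corollary}\label{c:pointwise}
Let $b\in L^2_{\loc}(\R^2;\R^2)$. Suppose that $b\ne0$ a.e.\ or, more generally, that
\begin{equation}\label{eq:pointwise}
\liminf_{r\to0}\frac1{r^3}\int_{B_r(x)}|b|\,dy=0
\end{equation}
for a.e.\ $x\in Z$. Then $b$ has neither outflow nor inflow. In particular it has the renormalization property with respect to every density.
\end{corollary}

The criterion also allows us to determine how far the $\BV$ assumption of \cite{BBG} can be weakened. A \emph{modulus} is a continuous, increasing, concave function $\omega$ on $[0,1]$ with $\omega(0)=0$. Let $\Lambda^\omega$ be the class of locally integrable functions or fields $a$ such that, for every ball $B$,
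\[
\int_B|a(x+z)-a(x)|\,dx\le C_B\,\omega(|z|)\qquad\text{for }|z|\le1.
\]
For $\omega(h)=h$ this is $\BV_{\loc}(\R^2)$, which is contained in $L^2_{\loc}(\R^2)$.

\begin{theorem}\label{t:modulus}
Let $\omega$ be a modulus, and consider the condition
\begin{equation}\label{eq:test}
\int_0^1\frac{\log(1/h)}{\omega(h)}\,dh=\infty.
\end{equation}
\begin{enumerate}
\item If \eqref{eq:test} holds, every $b\in L^2_{\loc}(\R^2;\R^2)$ with $|b|\in\Lambda^\omega$ has neither outflow nor inflow. In particular it has the renormalization property with respect to every density.
\item If \eqref{eq:test} fails, there is a continuous, compactly supported, divergence-free field $b\in\Lambda^\omega$ for which both uniqueness of densities and renormalization with respect to $\rho\equiv1$ fail.
\item If \eqref{eq:test} fails, there is a continuous, compactly supported field $b\in\Lambda^\omega$ with bounded divergence whose bounded solutions are determined by their initial data but not by their final data, and for which renormalization fails.
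\end{enumerate}
\end{theorem}

Thus a modulus behaving like $h\log^\alpha(1/h)$ is admissible exactly when $\alpha\le2$, and in (1) nothing is required of the direction of $b$. Part (3) shows that the equivalence of uniqueness and renormalization, valid for planar divergence-free fields, is lost already for bounded divergence.

\begin{remark}
None of the structural restrictions in the Main Theorem can be removed.

(a) The exponent $2$ is optimal, by an example of Nelson's type (see \cite{GK}). The field $b(x)=x_1x/|x|^3$ is nonzero a.e.\ and belongs to $L^p_{\loc}$ for all $p<2$. If $u$ is a bounded function of the polar angle $\theta$, then $\dive(ub)=\big(\int_0^{2\pi}u\cos\theta\,d\theta\big)\delta_0$. Hence $\dive b=0$, and $u=\1_{\{x_1>0\}}\sign x_2$ is a steady solution while $u^2$ is not. This field has $L^1$ modulus $h\log(1/h)$, so square integrability is needed in Theorem~\ref{t:modulus}(1) too.

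(b) For time-dependent planar fields, and for autonomous fields in $\R^3$, renormalization can fail even if $b$ is bounded, divergence-free and nowhere zero. It suffices to view Depauw's field \cite{Dep} in a fast moving frame, or as a field in space-time.

(c) Without near incompressibility, statement (2) is false for signed solutions. For $b=(\sign x_1,0)$ the function $\1_{\{|x_1|<t\}}\sign x_1$ is a bounded solution with zero initial datum (cf.\ \cite[Example 1.1]{ABRV}). We do not characterize uniqueness of signed solutions for such fields.
\end{remark}

\subsection{Structure of the paper}
In Section~\ref{s:setting} we represent a density, inside a ball, by a measure on curves.

In Section~\ref{s:level} we show that the paths traced by these curves do not branch, for any $b\in L^2_{\loc}$. We use the idea of \cite{BBG} that the curves which cross a small disc generate a local Hamiltonian. As in \cite{ABC13}, Moore's theorem excludes triods from most of its level sets. We do not need to disintegrate the equation on the level sets.

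Once branching is excluded, a particle can only choose how long to wait at the points of $Z$. This is the mechanism of non-uniqueness found in \cite{ABC14}. In Section~\ref{s:locality} we show by duality that outflow always produces it. In Section~\ref{s:transport} we show that, without outflow, the position of a particle determines its future. The Main Theorem follows in Section~\ref{s:main}.

Theorem~\ref{t:modulus} is proved in Section~\ref{s:modulus}. The examples are built on a Cantor set of positive area, in the spirit of the counterexamples to the weak Sard property and to the locality of the divergence in \cite{ABC13}.

\subsection{Notation}
We write:
\begin{itemize}
\item $\L^d$ and $\H^1$ for the Lebesgue and Hausdorff measures, $\mu\rest A$ for the restriction of a measure and $f_\#\mu$ for its image;
\item $B_r(x)$ for the open ball, $B_r:=B_r(0)$, and $a^\pm:=\max(\pm a,0)$;
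\item $\varrho_r$ for a standard radial mollifier supported in $\overline{B_r}$, and $\nabla^\perp:=(-\partial_2,\partial_1)$;
\item $\Gamma:=C([0,T];\R^2)$, and $e_t(\gamma):=\gamma(t)$;
\item $\xi:=b/|b|$ outside $Z$, and $\xi:=0$ on $Z$.
\end{itemize}
From now on $b$ is an everywhere defined Borel field in $L^2_{\loc}(\R^2;\R^2)$.

\section{Setting of the problem}\label{s:setting}

\subsection{Two superposition principles}
We rely on the following theorems of Ambrosio and Smirnov.

\begin{theorem}[{\cite{Amb}, \cite[Theorem 8.2.1]{AGS}}]\label{t:ambrosio}
Let $(\mu_t)_{t\in[0,T]}$ be a narrowly continuous family of finite nonnegative measures on $\R^2$ solving $\partial_t\mu_t+\dive(\tilde b\mu_t)=0$, where $\tilde b=\tilde b(t,x)$ is Borel and $\int_0^T\!\int|\tilde b|^2\,d\mu_t\,dt<\infty$. Then there is a finite measure $\eta$ on $\Gamma$, concentrated on absolutely continuous solutions of $\dot\gamma=\tilde b(t,\gamma)$, such that $(e_t)_\#\eta=\mu_t$ for all $t\in[0,T]$.
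\end{theorem}

\begin{theorem}[{\cite[Theorem C]{Smi}, see also \cite{PS}}]\label{t:smirnov}
Let $V\in L^1(\R^2;\R^2)$ and $\dive V=f\in L^1(\R^2)$. There is a finite measure $\Pi$ on the oriented curves of finite positive length, parametrized by arc length as $\sigma\colon[0,L_\sigma]\to\R^2$, with these properties. The initial points $\sigma(0)$ are distributed according to $f^+\L^2$. For $\Pi$-a.e.\ $\sigma$ we have $V(\sigma)\neq0$ and $\sigma'=V(\sigma)/|V(\sigma)|$ a.e.\ on $[0,L_\sigma]$. Finally, for every Borel $g\ge0$,
\[
\int\!\int_0^{L_\sigma}g(\sigma(s))\,ds\,d\Pi(\sigma)\le\int g\,|V|\,dx.
\]
\end{theorem}

\subsection{Plans}
Our densities may have infinite mass, and no growth condition is imposed in part (1) of the Main Theorem. We therefore work inside a ball.

\begin{definition}
Let $U$ be an open ball. A \emph{plan in $U$} is a finite measure $\eta$ on $\Gamma$, concentrated on absolutely continuous curves, such that:
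\begin{itemize}
\item for $\eta$-a.e.\ $\gamma$ we have $\dot\gamma(t)=b(\gamma(t))$ for a.e.\ $t\in\gamma^{-1}(U)$;
\item $((e_t)_\#\eta)\rest U\le C_\eta\L^2$ for some constant $C_\eta$ and all $t\in[0,T]$.
\end{itemize}
It \emph{represents} a density $\rho$ if $(e_t)_\#\eta=\rho_t\L^2$ on $U$ for all $t\in[0,T]$.
\end{definition}

A sum of two plans is a plan. Reversing time turns plans and densities of $b$ into plans and densities of $-b$. For every Borel $g\ge0$,
\begin{equation}\label{eq:occupation}
\int\!\int_0^T(g\1_U)(\gamma(t))\,dt\,d\eta(\gamma)\le C_\eta T\int_Ug\,dx.
\end{equation}

\begin{lemma}\label{l:plan}
Every density $\rho$ is represented by a plan in any given ball $U$.
\end{lemma}

\begin{proof}
Take $0\le\chi\in C_c^\infty(\R^2)$ with $\chi=1$ on $U$, and put
\[
S_t:=\rho_t\,b\cdot\nabla\chi,\qquad m_t:=\int_0^tS_s^-\,ds+\int_t^TS_s^+\,ds.
\]
Then $m\ge0$, $m=0$ on $U$, and $\partial_tm=-S$. Therefore $\partial_t(\chi\rho+m)+\dive(\chi\rho b)=0$. Apply Theorem~\ref{t:ambrosio} to $\mu_t=(\chi\rho_t+m_t)\L^2$ and $\tilde b=\chi\rho b/(\chi\rho+m)$, with $\tilde b:=b$ where the denominator vanishes. On $U$ we have $\mu_t=\rho_t\L^2$ and $\tilde b=b$.
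\end{proof}

\subsection{Streamlines}
A \emph{streamline} is a Lipschitz curve $\sigma$ such that $|\sigma'|=1$ and $\sigma'=\xi(\sigma)$ a.e. For an absolutely continuous $\gamma\in\Gamma$, set $\ell_\gamma(t):=\int_0^t|\dot\gamma|$ and let $\hat\gamma\colon[0,\ell_\gamma(T)]\to\R^2$ be the arc length parametrization, so that $\gamma=\hat\gamma\circ\ell_\gamma$. The map $\ell_\gamma$ sends the measure $|\dot\gamma|\,dt$ to Lebesgue measure, and $\hat\gamma'(\ell_\gamma)=\dot\gamma/|\dot\gamma|$ a.e.\ with respect to $|\dot\gamma|\,dt$. Hence, if $\eta$ is a plan in $U$, then for $\eta$-a.e.\ $\gamma$ the curve $\hat\gamma$ is a streamline on each interval on which it stays in $U$.

\section{Level sets and trajectories}\label{s:level}

\subsection{Streamlines in a set without triods}
A \emph{triod} is a union of three arcs which have a common endpoint and are otherwise disjoint. We recall two classical facts.

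\begin{theorem}\label{t:topology}
\leavevmode
\begin{enumerate}
\item {\rm(Moore \cite{Moo})} A family of pairwise disjoint triods in $\R^2$ is at most countable.
\item {\rm(See \cite[8.40]{Nad})} If a continuous image of $[0,1]$ in $\R^2$ is not a point and contains no triod, then it is an arc or a simple closed curve.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{l:triodfree}
Suppose that $E\subset\R^2$ contains no triod. If $\sigma_1,\sigma_2\colon[-\eps,\eps]\to E$ are streamlines and $\sigma_1(0)=\sigma_2(0)$, then $\sigma_1=\sigma_2$.
\end{lemma}

\begin{proof}
By Theorem~\ref{t:topology}(2), the union of the two images is an arc or a simple closed curve. It has finite length. Let $c$ be an arc length parametrization of it, extended periodically in the closed case, with $c(0)=\sigma_i(0)$. We can write $\sigma_i=c\circ\theta_i$ with $\theta_i$ continuous and $\theta_i(0)=0$.

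If $s<s'$ are close, then $|\theta_i(s')-\theta_i(s)|\le\H^1(\sigma_i([s,s']))\le s'-s$. So $\theta_i$ is $1$-Lipschitz, and $|\sigma_i'|=1$ forces $|\theta_i'|=1$ a.e. By the area formula, preimages of null sets under $\theta_i$ are null. The chain rule then gives
\[
\theta_i'=k(\theta_i)\quad\text{a.e.},\qquad\text{where } k:=\xi(c)\cdot c'.
\]
Let $P(y):=\int_0^yk$. Then $(P\circ\theta_i)'=(\theta_i')^2=1$ a.e., that is, $P(\theta_i(s))=s$. In particular $\theta_i$ is injective, so either $\theta_i(s)\equiv s$ or $\theta_i(s)\equiv-s$. In the first case $P(y)=y$ on $[-\eps,\eps]$, and in the second $P(y)=-y$ there. Since $P$ does not depend on $i$, we get $\theta_1=\theta_2$.
\end{proof}

\subsection{Local Hamiltonians}
Let $\eta$ be a plan in $U$, and let $D\subset U$ be an open disc. A \emph{crossing} of $D$ by $\gamma$ is an interval $(p,q)\subset(0,T)$ such that $\gamma((p,q))\subset D$ and $\gamma(p),\gamma(q)\notin D$. Along a crossing the curve has positive length.

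\begin{lemma}\label{l:hamiltonian}
There is a family of pairwise disjoint subsets of $D$, none of which contains a triod, such that $\eta$-a.e.\ $\gamma$ maps each of its crossings of $D$ into a member of the family.
\end{lemma}

\begin{proof}
Let $J(\gamma)$ be the union of the crossings of $\gamma$. It consists of the times $t$ with $\gamma(t)\in D$, $\gamma([0,t])\not\subset D$ and $\gamma([t,T])\not\subset D$, which is a Borel condition on $(\gamma,t)$. By \eqref{eq:occupation} there is $0\le r\in L^\infty(D)$ such that
\begin{equation}\label{eq:r}
\int_Dg\,r\,dx=\int\!\int_{J(\gamma)}g(\gamma(t))\,dt\,d\eta(\gamma)\qquad\text{for all Borel }g\in L^1(D).
\end{equation}
Take $g=b\cdot\nabla\varphi$ with $\varphi\in C_c^\infty(D)$. Each crossing contributes $\varphi(\gamma(q))-\varphi(\gamma(p))=0$, so $\dive(rb)=0$ in $D$. Consequently $rb=\nabla^\perp H$ for some $H\in W^{1,2}(D)$, and $b\cdot\nabla H=0$ a.e.

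Since $H$ may be discontinuous, we define its level sets by an argument going back to Fuglede \cite{Fug}. Choose $H_k\in C^\infty(\overline D)$ with $\sum_k\|H_k-H\|_{W^{1,2}(D)}<\infty$, and set
\[
E_h:=\{x\in D:\ H_k(x)\to h\text{ as }k\to\infty\},\qquad h\in\R.
\]
These Borel sets are pairwise disjoint. As $b\in L^2(D)$ and $b\cdot\nabla H_k=b\cdot\nabla(H_k-H)$ a.e., the function
\[
g:=\sum_k\big(|H_{k+1}-H_k|+|b\cdot\nabla H_k|\big)
\]
is integrable on $D$. By \eqref{eq:r}, $g\circ\gamma$ is integrable on $J(\gamma)$ for $\eta$-a.e.\ $\gamma$. Consider a crossing $(p,q)$ of such a curve. The sequence $H_k(\gamma(t))$ converges for a.e.\ $t\in(p,q)$. Moreover the oscillation of $H_k\circ\gamma$ on $(p,q)$ is at most $\int_p^q|b\cdot\nabla H_k|(\gamma)\,dt$, which tends to $0$. So $\gamma$ maps the whole interval $(p,q)$ into a single $E_h$.

By Moore's theorem, only countably many $E_h$ contain a triod. It remains to check that any fixed $E_h$ can be discarded. We have $H=h$ a.e.\ on $E_h$, and so $r|b|=|\nabla H|=0$ a.e.\ on $E_h$. By \eqref{eq:r},
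\[
\int\!\int_{J(\gamma)}\1_{E_h}(\gamma)\,|\dot\gamma|\,dt\,d\eta=0.
\]
Therefore $\eta$-a.e.\ curve maps no crossing into $E_h$.
\end{proof}

\subsection{Absence of branching}

\begin{proposition}\label{p:nobranch}
Let $\eta$ be a plan in $U$. There is a set $G\subset\Gamma$ of full measure with the following property. If $\gamma_1,\gamma_2\in G$, $0<s_i<\ell_{\gamma_i}(T)$ and $\hat\gamma_1(s_1)=\hat\gamma_2(s_2)\in U$, then $\hat\gamma_1(s_1+s)=\hat\gamma_2(s_2+s)$ for all $s$ close to $0$.
\end{proposition}

\begin{proof}
Let $G$ consist of the absolutely continuous curves which follow $b$ in $U$ and satisfy the conclusion of Lemma~\ref{l:hamiltonian} for all discs $D\subset U$ with rational centre and radius. Let $x$ be the common point, and choose $t_i$ with $\ell_{\gamma_i}(t_i)=s_i$. The curve $\gamma_i$ is constant neither on $[0,t_i]$ nor on $[t_i,T]$. Hence, for a sufficiently small rational disc $D\ni x$, each $t_i$ belongs to a crossing $(p_i,q_i)$ of $D$ by $\gamma_i$, and $\ell_{\gamma_i}(p_i)<s_i<\ell_{\gamma_i}(q_i)$. The images of both crossings contain $x$, so they lie in the same member of the family. Now apply Lemma~\ref{l:triodfree} to $\sigma_i=\hat\gamma_i(s_i+\cdot)$.
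\end{proof}

\section{One-sided locality of the divergence}\label{s:locality}

\subsection{The dual formulation}

\begin{lemma}\label{l:dual}
The following are equivalent:
\begin{enumerate}
\item[(a)] $b$ has no outflow;
\item[(b)] if $0\le w\in L^\infty(\R^2)$ has compact support and $f:=\dive(wb)\in L^\infty(\R^2)$, then $f\le0$ a.e.\ on $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (a). For $0\le\psi\in C_c^\infty(\R^2)$,
\[
\int f\psi\phi_n\,dx\le\int w\psi\,(b\cdot\nabla\phi_n)^-\,dx-\int w\phi_n\,b\cdot\nabla\psi\,dx.
\]
The right-hand side tends to $-\int_Zw\,b\cdot\nabla\psi\,dx=0$. Thus $\int_Zf\psi\,dx\le0$, which gives (b).

Assume (b). Fix a ball $B$ and consider the convex cone
\[
\mathscr C:=\big\{(\phi,\ b\cdot\nabla\phi-q):\ \phi\in C_c^\infty(\R^2),\ 0\le q\in L^1(B)\big\}\subset L^1(B)\times L^1(B).
\]
Let $(f,w)\in L^\infty(B)\times L^\infty(B)$ define a functional which is nonpositive on $\mathscr C$, and extend $f,w$ by zero. Then $w\ge0$ and $\dive(wb)=f$ in $\mathscr D'(\R^2)$, so that $\int_Zf\,dx\le0$ by (b). By the Hahn--Banach theorem, $(\1_Z,0)$ lies in the closure of $\mathscr C$. Hence for every $\eps>0$ there is a smooth $\phi$ with
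\[
\int_B\big(|\phi-\1_Z|+(b\cdot\nabla\phi)^-\big)\,dx<\eps.
\]
Compose $\phi$ with a smooth $\zeta\colon\R\to[0,1]$ such that $\zeta(0)=0$, $\zeta(1)=1$ and $0\le\zeta'\le2$. This at most doubles the integral. Taking $B=B_n$ and $\eps=1/n$ we obtain (a).
\end{proof}

The next observation is a variant of the locality result in \cite{BBG}.

\begin{lemma}\label{l:pointwise}
If $w\in L^\infty(\R^2)$ and $f=\dive(wb)\in L^\infty(\R^2)$, then $f(x)=0$ for a.e.\ $x$ satisfying \eqref{eq:pointwise}.
\end{lemma}

\begin{proof}
We have $|f*\varrho_r(x)|\le C\|w\|_\infty r^{-3}\int_{B_r(x)}|b|\,dy$, and $f*\varrho_r\to f$ a.e.
\end{proof}

\subsection{Trajectories leaving the zero set}

\begin{lemma}\label{l:leak}
Suppose that $b$ has outflow. Then there are $\delta\in(0,T)$, a ball $B$ and a nonzero finite measure $\nu$ on $C([0,\delta];\R^2)$, concentrated on absolutely continuous solutions of $\dot\gamma=b(\gamma)$, such that
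\begin{equation}\label{eq:leak}
(e_0)_\#\nu\le\L^2\rest(B\cap Z),\qquad\int_0^\delta(e_t)_\#\nu\,dt\le\L^2\rest(B\setminus Z).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{l:dual} there are $w$ and $f=\dive(wb)$, supported in a ball $B$, with $0\le w\le1$, $|f|\le1$ and $\int_Zf^+\,dx>0$. Let $\Pi$ be given by Theorem~\ref{t:smirnov} for $V=wb$. Then $\Pi$-a.e.\ $\sigma$ is a streamline, and for every Borel $g\ge0$
\begin{equation}\label{eq:time}
\int\!\int_0^{L_\sigma}\frac{g(\sigma(s))}{|b(\sigma(s))|}\,ds\,d\Pi(\sigma)\le\int_{B\setminus Z}g\,dx.
\end{equation}
Taking $g=1$, we see that for $\Pi$-a.e.\ $\sigma$ the function $\theta(s):=\int_0^s|b(\sigma)|^{-1}$ is absolutely continuous on $[0,L_\sigma]$. Its derivative is positive a.e., so its inverse is absolutely continuous too. The curve $\gamma:=\sigma\circ\theta^{-1}$ solves $\dot\gamma=b(\gamma)$ on $[0,\theta(L_\sigma)]$, and the inner integral in \eqref{eq:time} equals $\int_0^{\theta(L_\sigma)}g(\gamma(t))\,dt$. For small $\delta$, the set where $\sigma(0)\in Z$ and $\theta(L_\sigma)\ge\delta$ has positive $\Pi$-measure. Restrict $\Pi$ to this set and let $\nu$ be its image under $\sigma\mapsto\gamma|_{[0,\delta]}$.
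\end{proof}

Releasing mass from $Z$ along these curves at a constant rate gives a nontrivial solution.

\begin{proposition}\label{p:nonuniq}
If $b$ has outflow, there are two distinct densities $\rho^1,\rho^2$, compactly supported in space, and a time $t_0\in(0,T)$ such that $\rho^1_t=\rho^2_t$ for $t\le t_0$.
\end{proposition}

\begin{proof}
Let $\delta,B,\nu$ be as in Lemma~\ref{l:leak}. Put $t_0:=T-\delta$ and define $v_t$ by
\[
v_t\L^2:=\int_0^{(t-t_0)^+}\big[(e_s)_\#\nu-(e_0)_\#\nu\big]\,ds.
\]
By \eqref{eq:leak}, $-\delta\1_{B\cap Z}\le v_t\le\1_{B\setminus Z}$, and $v_t\ne0$ for $t>t_0$. For $\varphi\in C_c^\infty(\R^2)$ and $t>t_0$,
\begin{align*}
\frac d{dt}\int\varphi\,v_t\,dx&=\int\big[\varphi(\gamma(t-t_0))-\varphi(\gamma(0))\big]\,d\nu\\
&=\int_0^{t-t_0}\!\!\int(b\cdot\nabla\varphi)(\gamma(s))\,d\nu\,ds=\int v_t\,b\cdot\nabla\varphi\,dx.
\end{align*}
The last equality holds because $(e_0)_\#\nu$ is concentrated on $Z$. So $v$ is a bounded solution, and we can take $\rho^1:=\delta\1_{B\cap Z}$ and $\rho^2:=\rho^1+v$.
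\end{proof}

\section{Transport along the trajectories}\label{s:transport}

\subsection{The zero set is absorbing}

\begin{lemma}\label{l:absorbing}
Suppose that $b$ has no outflow, and let $\eta$ be a plan in $U$. There is a Borel set $Z_0\subset Z\cap U$ such that $\eta$-a.e.\ $\gamma$ has the following properties:
\begin{enumerate}
\item[(i)] $\dot\gamma(t)=b(\gamma(t))\ne0$ for a.e.\ $t$ such that $\gamma(t)\in U\setminus Z_0$;
\item[(ii)] if $\gamma(s)\in Z_0$ for some $s$, then $\gamma$ is constant on $[s,T]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pass to a subsequence in Definition~\ref{def:outflow} such that $\phi_n\to\1_Z$ pointwise outside a Borel null set $N$, and $\sum_n\int_U(b\cdot\nabla\phi_n)^-\,dx<\infty$. Let $Z_0:=(Z\cap U)\setminus N$. By \eqref{eq:occupation}, $\eta$-a.e.\ $\gamma$ spends zero time in $N\cap U$, which gives (i), and satisfies
\[
\int_{\gamma^{-1}(U)}(b\cdot\nabla\phi_n)^-(\gamma(t))\,dt\to0.
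\]
Suppose that $\gamma(s)\in Z_0$. If $t>s$ and $\gamma([s,t])\subset U$, then $\liminf_n\phi_n(\gamma(t))\ge\lim_n\phi_n(\gamma(s))=1$, and so $\gamma(t)\in Z\cup N$. Therefore $\dot\gamma=0$ a.e.\ from time $s$ until the first exit from $U$. It follows that no exit occurs, and (ii) holds.
\end{proof}

\subsection{The position determines the future}

\begin{lemma}\label{l:future}
Suppose that $b$ has no outflow, and let $\eta$ be a plan in $U$. There is a $\sigma$-compact set $G\subset\Gamma$ of full measure with the following property. If $\gamma_1,\gamma_2\in G$, $t_1,t_2\in(0,T)$ and $\gamma_1(t_1)=\gamma_2(t_2)\in U$, then $\gamma_1(t_1+h)=\gamma_2(t_2+h)$ for all small $h\ge0$.
\end{lemma}

\begin{proof}
By inner regularity there is a $\sigma$-compact set $G$ of full measure on which Proposition~\ref{p:nobranch} and Lemma~\ref{l:absorbing} apply. If the common point is in $Z_0$, the claim follows from (ii).

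Otherwise, (i) shows that $\gamma_i$ is constant neither on $[0,t_i]$ nor on $[t_i,T]$. Hence $s_i:=\ell_{\gamma_i}(t_i)$ lies in $(0,\ell_{\gamma_i}(T))$. By Proposition~\ref{p:nobranch} there are $\eps>0$ and $\sigma\colon[0,\eps]\to U$ such that $s_i+\eps<\ell_{\gamma_i}(T)$ and $\hat\gamma_i(s_i+\cdot)=\sigma$ on $[0,\eps]$ for $i=1,2$. Put $\lambda_i(h):=\ell_{\gamma_i}(t_i+h)-s_i$, and choose $h_0>0$ with $\lambda_i(h_0)\le\eps$. Then $\gamma_i(t_i+h)=\sigma(\lambda_i(h))$ for $0\le h\le h_0$.

The curve $\gamma_i$ still moves after time $t_i+h_0$, so by (ii) it has not met $Z_0$ before. By (i), $\lambda_i'=|b(\sigma(\lambda_i))|>0$ a.e.\ on $[0,h_0]$. A change of variables gives
\[
\int_0^{\lambda_i(h)}\frac{ds}{|b(\sigma(s))|}=h,\qquad 0\le h\le h_0,\quad i=1,2.
\]
The integrand is positive, and therefore $\lambda_1=\lambda_2$ on $[0,h_0]$.
\end{proof}

The lemma says nothing about the initial time. We reach it by using that $t_1$ and $t_2$ are allowed to differ.

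\begin{proposition}\label{p:flow}
Suppose that $b$ has no outflow. Let $\eta$ be a plan in $U$ and let $0\le s<t<T$. There are a Borel set $A\subset U$ and a Borel map $\Phi\colon A\to U$ such that, for $\eta$-a.e.\ $\gamma$,
\[
\gamma([s,t])\subset U\iff\gamma(s)\in A,\qquad\text{and in this case}\quad\gamma(t)=\Phi(\gamma(s)).
\]
\end{proposition}

\begin{proof}
Let $h:=t-s$, take $G$ from Lemma~\ref{l:future}, and consider the $\sigma$-compact set
\[
W:=\big\{(\gamma,\tau)\in G\times(0,T-h):\ \gamma([\tau,\tau+h])\subset U\big\}.
\]
Suppose that $(\gamma_1,\tau_1)\in W$, $(\gamma_2,\tau_2)\in G\times(0,T-h)$ and $\gamma_1(\tau_1)=\gamma_2(\tau_2)$. By Lemma~\ref{l:future} and continuity, $\gamma_1(\tau_1+\cdot)=\gamma_2(\tau_2+\cdot)$ on $[0,h]$. In particular $(\gamma_2,\tau_2)\in W$. So the image of $W$ under $(\gamma,\tau)\mapsto(\gamma(\tau),\gamma(\tau+h))$ is the graph of a map $\Phi\colon A\to U$. This graph is $\sigma$-compact, hence $A$ and $\Phi$ are Borel.

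Fix a point $x_*\notin U$ and set $\Phi:=x_*$ outside $A$. Let $X_\tau(\gamma):=\gamma(\tau+h)$ if $\gamma([\tau,\tau+h])\subset U$, and $X_\tau(\gamma):=x_*$ otherwise. We have shown that
\begin{equation}\label{eq:X}
X_\tau(\gamma)=\Phi(\gamma(\tau))\qquad\text{for }\gamma\in G,\ 0<\tau<T-h.
\end{equation}
This proves the statement when $s>0$.

For $s=0$ we need \eqref{eq:X} at $\tau=0$, for $\eta$-a.e.\ $\gamma$. If $\gamma(0)\notin U$, both sides equal $x_*$. On the set $\{\gamma(0)\in U\}$ we have $X_\tau\to X_0$ pointwise as $\tau\downarrow0$. It therefore suffices to show that $\Phi\circ e_\tau\to\Phi\circ e_0$ in measure on this set. By Lusin's theorem, $\Phi$ agrees with a continuous map on $U\setminus N$, where $N\subset U$ and $\L^2(N)<\eps$. The curves with $\gamma(0)\in N$ or $\gamma(\tau)\in N$ have measure at most $2C_\eta\eps$. The measure of those with $\gamma(0)\in U$ and $\gamma(\tau)\notin U$ tends to $0$. Since $\eps$ is arbitrary, the convergence follows.
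\end{proof}

\subsection{Solutions along the trajectories}

\begin{lemma}\label{l:constant}
Suppose that $b$ has neither outflow nor inflow. Let $\rho$ be a density, $u$ a Borel $\rho$-weak solution, and $U$ a ball. Then $\rho$ is represented by a plan $\eta$ in $U$ such that, for $\eta$-a.e.\ $\gamma$, the function $t\mapsto u(t,\gamma(t))$ is a.e.\ equal to a constant on each connected component of $I\cap\gamma^{-1}(U)$.
\end{lemma}

\begin{proof}
After an affine change of $u$ we may assume that $0\le u\le1$. Then $\rho^1:=\rho u$ and $\rho^2:=\rho(1-u)$ are densities. Represent them by plans $\eta^1,\eta^2$ in $U$, and let $\eta:=\eta^1+\eta^2$. Write $u_t:=u(t,\cdot)$. For a.e.\ $t\in I$ we have $\rho^1_t=u_t\rho_t$. Fix two such times $s<t$, and let $E:=\{\gamma:\gamma([s,t])\subset U\}$.

Apply Proposition~\ref{p:flow} to $\eta$ and to its time reversal. We obtain $\Phi\colon A\to U$ and $\Psi\colon A'\to U$ such that, up to $\eta$-null sets,
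\[
E=e_s^{-1}(A)=e_t^{-1}(A'),\qquad e_t=\Phi\circ e_s\ \text{ and }\ e_s=\Psi\circ e_t\ \text{ on }E.
\]
The same holds up to $\eta^1$-null sets. Hence, for every bounded Borel $\psi$,
\begin{align*}
\int_Eu_t(\gamma(t))\,\psi(\gamma(t))\,d\eta&=\int_{A'}\psi\,\rho^1_t\,dx=\int_E\psi(\gamma(t))\,d\eta^1\\
&=\int_A(\psi\circ\Phi)\,\rho^1_s\,dx=\int_Eu_s(\gamma(s))\,\psi(\gamma(t))\,d\eta.
\end{align*}
Choosing $\psi=u_t-u_s\circ\Psi$ on $A'$, we get $\int_E|u_t(\gamma(t))-u_s(\gamma(s))|^2\,d\eta=0$. This holds for a.e.\ pair $s<t$, and Fubini's theorem gives the claim.
\end{proof}

\section{Renormalization and uniqueness: proof of the Main Theorem}\label{s:main}

\begin{proof}[Proof of part {\rm(1)}]
Suppose that $b$ has neither outflow nor inflow. Let $\rho$ be a density, $u$ a $\rho$-weak solution, $\beta\in C^1(\R)$, and $\varphi\in C_c^\infty(I\times U)$ for some ball $U$. With the plan $\eta$ of Lemma~\ref{l:constant},
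\[
\int_0^T\!\!\int\rho\,\beta(u)\,(\partial_t\varphi+b\cdot\nabla\varphi)\,dx\,dt=\int\!\int_{\gamma^{-1}(U)}\beta\big(u(t,\gamma(t))\big)\,\frac d{dt}\varphi(t,\gamma(t))\,dt\,d\eta.
\]
On each component of $I\cap\gamma^{-1}(U)$ the first factor is constant, and $\varphi(t,\gamma(t))$ vanishes at both endpoints. So the integral is zero, and $\beta(u)$ is a $\rho$-weak solution.

Conversely, suppose that $b$ has outflow; the case of inflow follows by reversing time. Take $\rho^1,\rho^2$ from Proposition~\ref{p:nonuniq}. Let $\rho$ be either $\rho^1+\rho^2$ or any density bounded away from zero. Put $u:=(\rho^2-\rho^1)/\rho$, with $u:=0$ where $\rho=0$. This is a bounded $\rho$-weak solution. The function $\rho u^2$ is nonnegative and compactly supported in space. It vanishes for $t<t_0$, but not identically. Its integral in $x$ is thus not conserved, so it does not solve \eqref{eq:CE}. Hence renormalization fails with respect to $\rho$. This also proves the assertion on (1) for nearly incompressible fields.
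\end{proof}

\begin{proof}[Proof of part {\rm(2)}]
If $b$ has outflow, uniqueness fails by Proposition~\ref{p:nonuniq}. Suppose that it has none, and let $\rho^1,\rho^2$ be densities with $\rho^1_0=\rho^2_0$. Fix $t\in I$ and $0<r<R$. Represent $\rho^i$ by a plan $\eta^i$ in $U=B_R$. Then $\eta:=\eta^1+\eta^2$ is a plan, and its constant $C_\eta=\|\rho^1+\rho^2\|_\infty$ does not depend on $R$. Let $E:=\{\gamma:\gamma([0,t])\subset U\}$. By Proposition~\ref{p:flow} applied to $\eta$, the measure
\[
(e_t)_\#(\eta^i\rest E)=\Phi_\#(\rho^i_0\L^2\rest A)
\]
is the same for $i=1,2$. Therefore
\[
\int_{B_r}|\rho^1_t-\rho^2_t|\,dx\le\eta(F),\qquad F:=\{\gamma\notin E:\ \gamma(t)\in B_r\}.
\]
Write $|b|\le(1+|x|)(c+g)$, where $c\ge0$ is a constant and $0\le g\in L^1(\R^2)$. Almost every $\gamma\in F$ travels from $\partial B_R$ to $B_r$ inside $U$, following $b$. Differentiating $\log(1+|\gamma|)$ along this piece, we find
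\[
\log\frac{1+R}{1+r}\le cT+\int_0^T(g\1_U)(\gamma(s))\,ds.
\]
By \eqref{eq:occupation}, for large $R$,
\[
\eta(F)\le C_\eta T\,\|g\|_{L^1}\Big(\log\frac{1+R}{1+r}-cT\Big)^{-1}.
\]
Letting $R\to\infty$ gives $\rho^1_t=\rho^2_t$ on $B_r$, and $r$, $t$ are arbitrary.

Finally, let $\rho$ be a density bounded away from zero, and let $v$ be a bounded solution with $v_0=0$. For large $k$ both $k\rho$ and $k\rho+v$ are densities, with the same initial datum. Hence $v=0$.
\end{proof}

Corollary~\ref{c:pointwise} follows from the Main Theorem and Lemmas~\ref{l:dual} and~\ref{l:pointwise}, applied to $b$ and $-b$.

\section{The optimal modulus: proof of Theorem~\ref{t:modulus}}\label{s:modulus}

By concavity, $\Omega(h):=\omega(h)/h$ is nonincreasing. Splitting the integral at the points $2^{-2^j}$, we see that \eqref{eq:test} is equivalent to
\begin{equation}\label{eq:series}
\sum_{j\ge0}\alpha_j=\infty,\qquad\text{where }\alpha_j:=\frac{4^j}{\Omega(2^{-2^j})}.
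\end{equation}

\subsection{The time needed to leave the zero set}
We show that a trajectory starting from $Z$ needs, on average, a time at least of order $\alpha_{j+2}$ to cross the scales $2^{-n}$ with $2^j\le n<2^{j+1}$.

\begin{proof}[Proof of Theorem~\ref{t:modulus}{\rm(1)}]
The hypothesis is the same for $b$ and $-b$, so it suffices to exclude outflow. Suppose that $b$ has outflow. Take $\delta,B,\nu$ from Lemma~\ref{l:leak}, and let $m>0$ be the mass of $\nu$. By \eqref{eq:leak}, $\nu$-a.e.\ curve is nonconstant.

Let $a:=\chi|b|$, where $0\le\chi\in C_c^\infty(\R^2)$ equals $1$ on $B$. Then $a=0$ on $Z$, and $|\dot\gamma|=a(\gamma)$ a.e.\ for $\nu$-a.e.\ $\gamma$. Moreover $a\in\Lambda^\omega$, so that $a_h:=a*\varrho_h$ satisfies
\[
\|a_h-a\|_{L^1}\le C_0\,\omega(h),\qquad\|\nabla a_h\|_{L^1}\le C_0\,\Omega(h),\qquad0<h\le1.
\]
Let $r_n:=2^{-n}$, and let $\tau_n(\gamma)$ be the time spent by $\gamma$ in the annulus $\{y:r_n<|y-\gamma(0)|<2r_n\}$. The annuli are disjoint, so
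\begin{equation}\label{eq:total}
\sum_n\int\tau_n\,d\nu\le\delta m.
\end{equation}

\emph{Step 1: an inequality for a single curve.}
Fix $N=2^j$ and put
\[
h:=2^{-4N},\qquad M:=\frac{32\pi C_0\,\Omega(h)}{mN}.
\]
For $N\le n<2N$ set $\lambda_n:=Mr_n$ and
\[
F_n:=\{a>2\lambda_n,\ a_h\le\lambda_n\},\qquad S_n:=\{\lambda_n/2<a_h<\lambda_n\}.
\]
The sets $S_n$ are pairwise disjoint. Let $\gamma$ start at $x$, and suppose that it leaves $B_{2r_n}(x)$. It then meets the circle $\partial B_r(x)$ for every $r\in(r_n,2r_n)$, and at least one of the following cases occurs:
\begin{enumerate}
\item[(a)] $\gamma$ meets the circle at a point where $a\le2\lambda_n$;
\item[(b)] $\gamma$ meets the circle at a point of $F_n$;
\item[(c)] $a_h>\lambda_n/2$ on the whole circle;
\item[(d)] $a_h$ takes both values $\lambda_n/2$ and $\lambda_n$ on the circle.
\end{enumerate}
Indeed, if (a) and (b) fail, then $a_h>\lambda_n$ somewhere on the circle.

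The radii reached by $\gamma$ during a Borel set of times $J$ have measure at most $\int_J|\dot\gamma|\,dt$. So the radii of type (a) have measure at most $2\lambda_n\tau_n$, and those of type (b) at most $\int_0^\delta(a\1_{F_n})(\gamma)\,dt$. In case (d), $\int_{S_n\cap\partial B_r(x)}|\nabla a_h|\,d\H^1\ge\lambda_n/2$. We estimate the radii of types (c) and (d) in polar coordinates, add the four bounds, and divide by $r_n$. The result is
\begin{equation}\label{eq:single}
1\le2M\tau_n(\gamma)+\frac2{\lambda_nr_n}\int_{S_n\cap B_{2r_n}(x)}|\nabla a_h|\,dy+R_n(\gamma),
\end{equation}
where
\[
R_n(\gamma):=\1_{\{\gamma([0,\delta])\subset B_{2r_n}(x)\}}+\frac1{r_n}\int_0^\delta(a\1_{F_n})(\gamma)\,dt+\frac{\L^2\big(B_{2r_n}(x)\cap\{a_h>\lambda_n/2\}\big)}{r_n^2}.
\]
Because of the first term of $R_n$, \eqref{eq:single} also holds for curves which do not leave $B_{2r_n}(x)$.

\emph{Step 2: the remainder.}
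On $F_n$ we have $a\le2|a-a_h|$. On $Z\cap\{a_h>\lambda_n/2\}$ we have $|a-a_h|>\lambda_n/2$. By \eqref{eq:leak} and Fubini's theorem,
\begin{align*}
\int R_n\,d\nu\le{}&\nu\big(\{\gamma:\gamma([0,\delta])\subset B_{2r_n}(\gamma(0))\}\big)+\int_{B\cap Z}\frac{\L^2(B_{2r_n}(x)\setminus Z)}{r_n^2}\,dx\\
&+\frac{2C_0\,\omega(h)}{r_n}+\frac{8\pi C_0\,\omega(h)}{\lambda_n}.
\end{align*}
The first two terms tend to $0$ as $n\to\infty$, because the curves are nonconstant and by the Lebesgue density theorem. If $\Omega(h)\le N^3$, the last two terms are $O(N^32^{-2N})$. Hence, if $j$ is large and $\Omega(h)\le N^3$, then $\int R_n\,d\nu\le m/4$ for all $N\le n<2N$.

\emph{Step 3: summation.}
For such $j$, integrate \eqref{eq:single} with respect to $\nu$ and sum over $N\le n<2N$. Since $(e_0)_\#\nu\le\L^2$ and the $S_n$ are disjoint, the middle terms contribute at most
\[
\sum_{n=N}^{2N-1}\frac{8\pi}M\int_{S_n}|\nabla a_h|\,dy\le\frac{8\pi C_0\,\Omega(h)}M=\frac{mN}4.
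\]
It follows that
\[
\sum_{n=N}^{2N-1}\int\tau_n\,d\nu\ge\frac{mN}{4M}=c\,\frac{N^2}{\Omega(h)}=\frac c{16}\,\alpha_{j+2},
\]
where $c>0$ does not depend on $j$. By \eqref{eq:total}, the sum of $\alpha_{j+2}$ over these $j$ is finite. If instead $\Omega(h)>N^3$, then $\alpha_{j+2}\le16\cdot2^{-j}$. Thus $\sum_j\alpha_j<\infty$, which contradicts \eqref{eq:series}.
\end{proof}

\subsection{A field which drains a Cantor set}
From now on we assume that $\sum_j\alpha_j<\infty$.

\subsubsection*{Parameters}
Let $\eps_j:=\sum_{i\ge0}2^{-|i-j|}\alpha_i$. Then $\eps_j\ge\alpha_j$, $\sum_j\eps_j<\infty$ and $1/2\le\eps_{j+1}/\eps_j\le2$. Put $g_n:=2^{-j}\eps_j$ for $2^j\le n<2^{j+1}$, and $g_0:=g_1$. Then
\begin{equation}\label{eq:g}
\sum_ng_n<\infty,\qquad\frac14\le\frac{g_{n+1}}{g_n}\le1,\qquad g_n\ge\frac{\eps_0}{(n+1)^2}.
\end{equation}
Moreover, for $2^j\le k<2^{j+1}$,
\begin{equation}\label{eq:gsum}
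\sum_{n\le k}\frac1{g_n}\le\frac{k+1}{g_k}\le\frac{2\cdot4^j}{\alpha_j}\le2\,\Omega(2^{-k}).
\end{equation}
Define
\[
d_n:=\frac{2^{-n}g_n}{8\sum_kg_k},\qquad d_{-1}:=2d_0,\qquad s_0:=1,\qquad s_{n+1}:=\frac{s_n}2-2d_n.
\]
Then $2^ns_n$ decreases to $1/2$. In particular $s_{n+1}\ge2^{-n-2}\ge2d_n$.

\subsubsection*{Squares}
Let $Q_0:=[-1,1]^2$ and $\QQ_0:=\{Q_0\}$. The \emph{children} of a square $Q\in\QQ_n$ with centre $z$ are the four closed squares with centres $z+(\pm s_n/2,\pm s_n/2)$ and side $2s_{n+1}$. They form the family $\QQ_{n+1}$. Each child is at distance $2d_n$ from the boundary of its parent, and distinct squares of $\QQ_{n+1}$ are at least $4d_n$ apart. The compact set
\[
K:=\bigcap_n\bigcup_{Q\in\QQ_n}Q
\]
satisfies $K=-K$ and $\L^2(K\cap Q)=4^{-n}$ for $Q\in\QQ_n$. For such a square put $p_Q:=z+(s_n+d_{n-1},0)$. We call the segment from $z+(s_n,0)$ to $p_Q$ the \emph{outlet} of $Q$.

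\subsubsection*{Paths}
Fix $Q\in\QQ_n$, take coordinates centred at its centre, and write $c:=s_n/2$, $d:=d_n$, so that $c\ge4d$. The children of $Q$ fill the set where both $|x_1|$ and $|x_2|$ lie in $[2d,2c-2d]$. For each child $Q'$ we define a polygonal path $P_{Q'}$ from $p_{Q'}$ to $p_Q$ by listing its vertices. With $y=\pm c$, they are
\begin{align*}
&(2c-d,y),\ (2c-d,0),\ p_Q&&\text{if $Q'$ has centre }(c,y),\\
&(-d,y),\ (-d,y-c+d),\ (2c-d,y-c+d),\ (2c-d,0),\ p_Q&&\text{if $Q'$ has centre }(-c,y).
\end{align*}
Let $\Sigma_Q$ be the union of these four paths and of the outlets of the four children. We need two properties.
\begin{enumerate}
\item[(P1)] Each path stays at distance at least $d$ from all squares of $\QQ_{n+1}$. Apart from its last segment, it lies in $Q$ at distance at least $d$ from $\partial Q$.
\item[(P2)] The set $\Sigma_Q$ is at distance at least $2d$ from its reflection through the centre of $Q$.
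\end{enumerate}
The first is read off from the list of vertices. For the second, note that the reflection lies in $\{x_1\le2d\}$, so the part of $\Sigma_Q$ in $\{x_1\ge2c-2d\}$ and its reflection can be ignored. The rest of $\Sigma_Q$ has heights $x_2\in[-2c+d,-c]\cup[d,c]$. It is contained in the union of the half-plane $\{x_1\le-d\}$ and the lines $\{x_2=d\}$, $\{x_2=-2c+d\}$. The half-plane is at distance $2d$ from its reflection, and the reflected lines are at distance at least $2d$ from the heights just listed. This proves (P2).

\subsubsection*{The field}
For a path $P$ from $p$ to $q$, let $[P]$ be the vector measure given by its unit tangent times arc length. Then $\dive[P]=\delta_p-\delta_q$. Let $\psi_n:=\varrho_{d_n/10}$ and
\[
W_n(x):=x\int_0^1(\psi_{n+1}-\psi_n)(tx)\,t\,dt.
\]
This smooth field vanishes for $|x|\ge d_n/10$ and has divergence $\psi_{n+1}-\psi_n$. Since $d_{n+1}\ge d_n/8$, we have $|W_n|\le C/d_n$ and $|\nabla W_n|\le C/d_n^2$. Define
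\[
V_n:=4^{-n-1}\sum_{Q'\in\QQ_{n+1}}\big([P_{Q'}]*\psi_n+W_n(\cdot-p_{Q'})\big),\qquad V:=\sum_{n\ge0}V_n.
\]

\begin{lemma}\label{l:V}
The field $V$ is continuous, compactly supported, smooth outside $K$, and belongs to $\Lambda^\omega$. Moreover:
\begin{enumerate}
\item[(i)] $V=0$ on $K$, and $\dive V=\1_K-\psi_0(\cdot-p_{Q_0})$;
\item[(ii)] for every $x$, at least one of $V(x)$, $V(-x)$ is zero;
\item[(iii)] $V$ has no inflow.
\end{enumerate}
\end{lemma}

\begin{proof}
The four terms of $V_n$ with a common parent $Q\in\QQ_n$ are supported within distance $d_{n-1}+d_n/10<\frac32d_{n-1}$ of $Q$. So terms with different parents have disjoint supports, and for $n\ge1$ the field $V_n$ is supported in the squares of $\QQ_{n-1}$. By (P1), $V_n$ vanishes on the squares of $\QQ_{n+1}$. Hence $V=0$ on $K$, and the series is locally finite outside $K$.

Each path has at most four segments and length at most $C2^{-n}$. Therefore
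\[
\|V_n\|_{L^\infty}\le\frac{C2^{-n}}{g_n},\qquad\|V_n\|_{L^1}\le C2^{-n},\qquad\|\nabla V_n\|_{L^1}\le\frac C{g_n}.
\]
By \eqref{eq:g} the series converges uniformly. If $2^{-k-1}<|z|\le2^{-k}$ with $k\ge1$, then \eqref{eq:gsum} gives
\[
\|V(\cdot+z)-V\|_{L^1}\le C|z|\sum_{n\le k}\frac1{g_n}+C\sum_{n>k}2^{-n}\le C|z|\,\Omega(2^{-k})\le C\omega(|z|).
\]
Thus $V\in\Lambda^\omega$.

We have $\dive V_n=\mu_{n+1}-\mu_n$, where $\mu_n:=4^{-n}\sum_{Q\in\QQ_n}\psi_n(\cdot-p_Q)$. Since $\mu_n\to\1_K$ in distributions, (i) follows.

To prove (ii), let $x$ belong to $Q\in\QQ_n$ but to none of its children. Only $V_n$ and $V_{n+1}$ can be nonzero at $x$. By (P1), the latter requires $x$ to be within $d_{n+1}/10$ of the outlet of a child of $Q$. Hence $V(x)\ne0$ implies $\dist(x,\Sigma_Q)\le d_n/10$. The same argument applies to $-x\in-Q$. Since $\Sigma_{-Q}$ is a translate of $\Sigma_Q$, it shows that $V(-x)\ne0$ only if $x$ is within $d_n/10$ of the reflection of $\Sigma_Q$ through the centre of $Q$. By (P2) these two conditions exclude each other. Outside $Q_0$ the field $V$ is supported near the outlet of $Q_0$, where $x_1>0$. This proves (ii).

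For (iii), let $0\le w\in L^\infty$ and $f:=\dive(wV)\in L^\infty$. By Lemma~\ref{l:dual} we must show that $f\ge0$ a.e.\ on $\{V=0\}$. At a.e.\ zero of $V$ outside $K$ we have $\nabla V=0$, so $f=0$ there by Lemma~\ref{l:pointwise}. Now let $Q\in\QQ_n$. By (P1) and the bounds on the supports, in the part of $Q$ within distance $d_n/2$ of $\partial Q$ only the last segments of the four paths contribute to $V$. There $V$ is a nonnegative multiple of $(1,0)$, supported near the midpoint of the right side of $Q$. Hence the Lipschitz function $\phi_\eps:=\min\{1,\dist(\cdot,\R^2\setminus Q)/\eps\}$ satisfies $V\cdot\nabla\phi_\eps\le0$ for $\eps<d_n/2$, and
\[
\int_Qf\,dx=-\lim_{\eps\to0}\int w\,V\cdot\nabla\phi_\eps\,dx\ge0.
\]
By the Lebesgue differentiation theorem, $f\ge0$ a.e.\ on $K$.
\end{proof}

\subsection{The counterexamples}

\begin{proof}[Proof of Theorem~\ref{t:modulus}{\rm(2)}]
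Let $P$ be the path from $p_{Q_0}$ to $-p_{Q_0}$ along the upper half of the boundary of $[-1-2d_0,1+2d_0]^2$. Set
\[
b(x):=V(x)+V(-x)+([P]*\psi_0)(x).
\]
This field is continuous, compactly supported and belongs to $\Lambda^\omega$. By Lemma~\ref{l:V}(i) it is divergence-free and vanishes on $K$. Take $0\le\chi\in C_c^\infty(\R^2)$, equal to $1$ near $Q_0$ and supported within distance $d_0$ of $Q_0$. Let $w:=\chi\1_{\{V\ne0\}}$. By Lemma~\ref{l:V}(ii), $wb=\chi V$. So $\dive(wb)$ is bounded and equals $1$ a.e.\ on $K$. By Lemma~\ref{l:dual}, $b$ has outflow, and the Main Theorem gives the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:modulus}{\rm(3)}]
Let $b:=-V$. It has bounded divergence, so it is nearly incompressible. By Lemma~\ref{l:V}(iii) it has no outflow, and thus its bounded solutions are determined by their initial data. On the other hand, $V=0$ and $\dive V=1$ a.e.\ on $K$. Applying Lemma~\ref{l:dual} to $V$, with $w=1$ on its support, we see that $b$ has inflow. By the Main Theorem and its time reversal, renormalization fails and bounded solutions are not determined by their final data.
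\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC13} G.~Alberti, S.~Bianchini, and G.~Crippa. Structure of level sets and Sard-type properties of Lipschitz maps. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 12:863--902, 2013.

\bibitem{ABC14} G.~Alberti, S.~Bianchini, and G.~Crippa. A uniqueness result for the continuity equation in two dimensions. \emph{J. Eur. Math. Soc.}, 16:201--234, 2014.

\bibitem{Amb} L.~Ambrosio. Transport equation and Cauchy problem for BV vector fields. \emph{Invent. Math.}, 158:227--260, 2004.

\bibitem{ABRV} L.~Ambrosio, S.~Bianchini, F.~Renzi, and F.~Vitillaro. Non-branching properties of Regular Lagrangian Flows and well posedness of the continuity equation in the class of nonnegative solutions. arXiv:2610.17129, 2026.

\bibitem{AGS} L.~Ambrosio, N.~Gigli, and G.~Savar\'e. \emph{Gradient flows in metric spaces and in the space of probability measures}. Birkh\"auser, second edition, 2008.

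\bibitem{BB} S.~Bianchini and P.~Bonicatto. A uniqueness result for the decomposition of vector fields in $\R^d$. \emph{Invent. Math.}, 220:255--393, 2020.

\bibitem{BBG} S.~Bianchini, P.~Bonicatto, and N.~A. Gusev. Renormalization for autonomous nearly incompressible BV vector fields in two dimensions. \emph{SIAM J. Math. Anal.}, 48:1--33, 2016. arXiv:1412.6387.

\bibitem{BG} S.~Bianchini and N.~A. Gusev. Steady nearly incompressible vector fields in two-dimension: chain rule and renormalization. \emph{Arch. Ration. Mech. Anal.}, 222:451--505, 2016.

\bibitem{BD} F.~Bouchut and L.~Desvillettes. On two-dimensional Hamiltonian transport equations with continuous coefficients. \emph{Differential Integral Equations}, 14:1015--1024, 2001.

\bibitem{DeL} C.~De~Lellis. Notes on hyperbolic systems of conservation laws and transport equations. In \emph{Handbook of differential equations: evolutionary equations}, vol.~III, pages 277--382. Elsevier, 2007.

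\bibitem{Dep} N.~Depauw. Non unicit\'e des solutions born\'ees pour un champ de vecteurs BV en dehors d'un hyperplan. \emph{C. R. Math. Acad. Sci. Paris}, 337:249--252, 2003.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.}, 98:511--547, 1989.

\bibitem{DG} R.~V. Dribas and N.~A. Gusev. On chain rule and renormalization. arXiv:2606.08330, 2026.

\bibitem{Fug} B.~Fuglede. Extremal length and functional completion. \emph{Acta Math.}, 98:171--219, 1957.

\bibitem{GK} N.~A. Gusev and M.~V. Korobkov. The Nelson conjecture and chain rule property. arXiv:2411.09338, 2024.

\bibitem{GKPZ} N.~A. Gusev, M.~V. Korobkov, E.~Yu. Panov, and K.~Yu. Zamana. On flows generated by square-integrable vector fields. arXiv:2609.03831, 2026.

\bibitem{Hau} M.~Hauray. On two-dimensional Hamiltonian transport equations with $L^p_{\loc}$ coefficients. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 20:625--644, 2003.

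\bibitem{Moo} R.~L. Moore. Concerning triods in the plane and the junction points of plane continua. \emph{Proc. Natl. Acad. Sci. USA}, 14:85--88, 1928.

\bibitem{Nad} S.~B. Nadler, Jr. \emph{Continuum theory: an introduction}. Marcel Dekker, 1992.

\bibitem{PS} E.~Paolini and E.~Stepanov. Decomposition of acyclic normal currents in a metric space. \emph{J. Funct. Anal.}, 263:3358--3390, 2012.

\bibitem{Smi} S.~K. Smirnov. Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows. \emph{St. Petersburg Math. J.}, 5:841--867, 1994.

\end{thebibliography}

\end{document}
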